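\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}

\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[A short proof of Yoshikawa's modularity theorem]{A short proof of modularity of elliptic curves over abelian totally real fields unramified at 3, 5, and 7}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yoshikawa showed that elliptic curves over an abelian totally real field unramified at 3, 5, and 7 are modular.
We give a short proof that needs modularity lifting only under the Taylor-Wiles hypothesis.
It simplifies a prime switch due to OpenAI, replacing the study of degenerate fibres by a computation with one cocycle.
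\end{abstract}

\maketitle

\section{Introduction}

An elliptic curve $E$ over a totally real field $K$ is called modular when $L(E,s)$ is the $L$-function of a Hilbert newform over $K$ of parallel weight $2$.
For $K=\mathbb{Q}$ this always holds, by the work of Wiles \cite{Wi}, Taylor-Wiles \cite{TW}, and Breuil-Conrad-Diamond-Taylor \cite{BCDT}.
Much later work has been directed at the general case:

\begin{Conj}
\label{conj}
All elliptic curves over totally real number fields are modular.
\end{Conj}

Freitas-Le Hung-Siksek \cite{FLS} settled the case of real quadratic fields.
Yoshikawa then obtained the following theorem, which is the subject of this note.

\begin{Thm}[{\cite[Theorem 1.2]{Yo}}]
\label{main}
If $K$ is a finite totally real abelian extension of $\mathbb{Q}$ in which $3$, $5$, and $7$ are unramified, then every elliptic curve over $K$ is modular.
\end{Thm}

The proof in \cite{Yo} depends on three lifting theorems that go beyond the Taylor-Wiles hypothesis \cite{SW1,SW2,Th}.
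It also uses the 3-5 and 3-7 switches, a classification of mod $5$ and mod $7$ images, and a case analysis of additive reduction based on results of Kraus.
In October 2026, OpenAI \cite{OA} introduced a new prime switch and used it over imaginary quadratic fields.
According to \cite[Remark 1.1]{MPV}, a very recent preprint of Le Hung \cite{LH} treats arbitrary totally real fields.

We prove Theorem \ref{main} by a simplified form of the switch in \cite{OA}.
Of the ingredients of \cite{Yo} listed above, only the 3-5 switch remains, and the reduction type of $E$ is never examined.

\begin{Rem}
The family of curves in Section \ref{pfchain} and the chain \eqref{eqchain} below are taken from \cite{OA}.
Our contribution is to establish the required properties of the chain from the smooth fibres alone; see Remark \ref{compare}.
The argument uses only that $K$ is totally real, so it proves Conjecture \ref{conj}, for which we claim no priority.
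\end{Rem}

The proof has three steps.

We begin, in Section \ref{top}, with an elementary fact about a torus with two punctures: three suitable Dehn twists have no common eigenvector in its twisted cohomology, over any field of coefficients.

In Section \ref{pfchain}, we use this fact to connect $E$ with an elliptic curve whose mod $5$ representation is large.
The statement needs some terminology.
Fix a prime $p\geq 7$, and put
\[
L=K(\zeta_{3p}),\qquad F=K(\zeta_{3p}+\zeta_{3p}^{-1}).
\]
An abelian variety $A/F$ has \emph{real multiplication} if $\mathrm{End}_F(A)\otimes\mathbb{Q}$ is given a totally real subfield of degree $\dim A$, fixed by the Rosati involution of a polarization over $F$.
This subfield splits $H^1(A,\Ql)$ into two-dimensional representations of $G_F$, the \emph{$\ell$-adic components} of $A$. (\'Etale cohomology is always taken over $\bar K$.)
We write $A\equiv_\ell A'$ if $A$ and $A'$ have $\ell$-adic components whose restrictions to $G_L$ have the same semisimplified reduction.
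The congruence is called \emph{irreducible} if this representation of $G_L$ over $\Fl$ is irreducible.

\begin{Prop}
\label{chain}
For any elliptic curve $E$ over a totally real field $K$ and any prime $p\geq 7$, there exist a quadratic twist $A_1$ of $E$ over $K$ and abelian varieties $A_3$, $A_{3p}$, $A_p$ over $F$ with real multiplication, with the following properties.
\begin{enumerate}
\item $A_3$ is an elliptic curve, and $G_{F(\zeta_5)}$ acts absolutely irreducibly on $A_3[5]$.
\item There are congruences
\begin{equation}
\label{eqchain}
A_3\ \equiv_p\ A_{3p}\ \equiv_3\ A_p\ \equiv_p\ A_1,
\end{equation}
of which the first two are irreducible.
\end{enumerate}
\end{Prop}

In Section \ref{pfmain}, we take $p$ so large that the third congruence is irreducible as well.
The curve $A_3$ is modular by the 3-5 switch, and the usual lifting theorem carries modularity along \eqref{eqchain} from left to right.

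\section{Topological computations}
\label{top}

The following notation is in force throughout this section.
\begin{enumerate}
\item $T$ is a complex elliptic curve $y^2=h(x)$, and $e_1,e_2,e_3$ are the roots of the cubic $h$. Thus $x:T\to\mathbb{P}^1$ is a double cover branched at $e_1,e_2,e_3,\infty$.
\item $P\in T$ is a point with $2P\neq O$, and $Y=T\setminus\{\pm P\}$.
\item $k$ is a field, and $\cL$ is the rank one local system on $Y$ given by a character $\chi:\pi_1(Y)\to k^\times$. We assume that $\chi$ is non-trivial on a small loop around $P$, and hence also on a small loop around $-P$.
\end{enumerate}
Recall that $H^1(Y,\cL)$ is the space of cocycles $\xi:\pi_1(Y)\to k$, that is, maps with $\xi(gg')=\xi(g)+\chi(g)\xi(g')$, modulo the multiples of $\chi-1$.

\subsection*{One disc}

Let $D\subset T$ be a closed disc with $\pm P$ in its interior, and let $\tau$ be a Dehn twist supported in a thin collar of $\partial D$ inside $D$.
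Place the base point on $\partial D$.
The class $u$ of $\partial D$ is the commutator of two loops $a,b$ generating the fundamental group of $T\setminus\mathrm{int}(D)$.
The group $\pi_1(D\setminus\{\pm P\})$ is generated by $u$ and a loop $c$ around $P$.
For a suitable orientation of $u$, we have
\[
\tau(a)=a,\qquad \tau(b)=b,\qquad \tau(c)=ucu^{-1}.
\]
Since $a,b,c$ generate $\pi_1(Y)$, the twist $\tau$ preserves $\chi$ and acts on $H^1(Y,\cL)$.

\begin{Lem}
\label{one}
Every eigenvector of $\tau$ in $H^1(Y,\cL)$ restricts to zero on $D\setminus\{\pm P\}$.
\end{Lem}

\begin{proof}
Represent the eigenvector by a cocycle $\xi$, so that
\begin{equation}
\label{eigen}
\xi\circ\tau=\lambda\xi+m(\chi-1)
\end{equation}
for some $\lambda,m\in k$.
As $\chi(u)=1$, the cocycle rule gives
\[
\xi(ucu^{-1})=\xi(c)+(1-\chi(c))\,\xi(u).
\]
Suppose that $\xi(u)\neq 0$.
Evaluating \eqref{eigen} at $u$ gives $\lambda=1$.
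Evaluating at $c$ then gives $m=-\xi(u)\neq 0$, and evaluating at $a$ and $b$ gives $\chi(a)=\chi(b)=1$.
But then $\xi$ is additive on $\langle a,b\rangle$ and kills the commutator $u$, a contradiction.

Hence $\xi(u)=0$.
Since $\chi(c)\neq 1$, we can subtract a multiple of $\chi-1$ so that $\xi$ vanishes at both $u$ and $c$.
\end{proof}

\subsection*{Three discs}

Join $x(P)$ to $e_1,e_2,e_3$ by simple polygonal arcs $\gamma_1,\gamma_2,\gamma_3$ in $\mathbb{C}$ that meet only at $x(P)$.
Thicken $\gamma_i$ to a closed disc $\Delta_i$ that has $\gamma_i$ in its interior and contains no branch point other than $e_i$.
Then $D_i=x^{-1}(\Delta_i)$ is a closed disc with $\pm P$ in its interior.
Let $\tau_i$ be the corresponding Dehn twist.

\begin{Cor}
\label{three}
The twists $\tau_1,\tau_2,\tau_3$ have no common eigenvector in $H^1(Y,\cL)$.
\end{Cor}

\begin{proof}
Regard a common eigenvector as an $\cL$-torsor on $Y$.
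By Lemma \ref{one}, it has a section over each $D_i\setminus\{\pm P\}$.
On a small punctured disc around $P$ or $-P$ these three sections agree, because $\cL$ has no non-zero section there.

Let $N$ be the inverse image under $x$ of a thin regular neighbourhood of the tree $\gamma_1\cup\gamma_2\cup\gamma_3$.
It consists of two small discs around $\pm P$ and three disjoint bands joining them, the $i$th band lying in $D_i$.
So our sections glue to a section over $N\setminus\{\pm P\}$.
The closure of $T\setminus N$ is a double cover of a disc branched only at $\infty$, and hence is a disc.
The torsor is trivial on this disc, so the section extends over it from the boundary circle.
Thus the class of the torsor is zero, a contradiction.
\end{proof}

\section{Proof of Proposition \ref{chain}}
\label{pfchain}

Put $n=3p$, fix an embedding $\bar K\subset\mathbb{C}$, and write $E$ as $y^2=h(x)$.
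Following \cite{OA}, consider the quadratic twists
\[
E_t:\ h(t)y^2=h(x),\qquad\text{with the points}\quad R_t=(t,1),\quad P_t=nR_t.
\]
If $R\in E$ has $x(R)=t$, then $(x,y)\mapsto(x,y(R)y)$ identifies $(E_t,R_t)$ with $(E,R)$.
Hence the conditions that $h(t)\neq 0$ and that $O,\pm R_t,\pm P_t$ be distinct define a non-empty open set $U\subset\mathbb{A}^1_K$.
By Abel's theorem, there is a unique function $f_t$ on $E_t$, depending algebraically on $t\in U$, such that
\[
\mathrm{div}(f_t)=(P_t)-(-P_t)-n(R_t)+n(-R_t),\qquad f_t(O)=1.
\]
The product $f_t(Z)f_t(-Z)$ has no zeros or poles, so it equals $1$.

Let $C_t\to E_t$ be the cover of smooth projective curves given by $w^n=f_t$.
It is totally ramified at $\pm P_t$, and is a $\mu_n$-torsor over $Y_t=E_t\setminus\{\pm P_t\}$.
Let $\psi$ be a character of $\mu_n$ with values in $\Ql^\times$ or $\Fl^\times$.
The locally constant functions on the torsor that transform by $\psi$ form a rank one local system $\cL_\psi$ on $Y_t$.
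Put
\[
H_t(\psi)=H^1(Y_t,\cL_\psi).
\]
For $t\in U(K)$, this is a representation of $G_L$.
If $\psi\neq 1$, then $\cL_\psi$ has non-trivial monodromy around $P_t$, so its $H^0$ vanishes.
Since $Y_t$ is affine with Euler characteristic $-2$, we then have $\dim H_t(\psi)=2$.

\begin{Lem}
\label{irred}
There exists $t\in U(K)$ such that $G_{L(\zeta_5)}$ acts irreducibly on $H_t(\psi)$ for all $\ell\in\{3,5,p\}$ and all non-trivial $\psi:\mu_n\to\Fl^\times$.
\end{Lem}

\begin{proof}
The family $(Y_t)$ is the complement of two disjoint sections in a smooth proper family in characteristic zero.
So, for each of the finitely many $\psi$, the spaces $H_t(\psi)$ are the stalks of a local system on $U_{L(\zeta_5)}$.
Its monodromy group is finite, as $\psi$ takes values in a finite field.
By Hilbert's irreducibility theorem, there is a $t$ for which $G_{L(\zeta_5)}$ maps onto each of these monodromy groups.
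We may take $t\in U(K)$, since a Hilbert subset of a finite extension of $K$ contains a Hilbert subset of $K$ \cite[Corollary 12.2.3]{FJ}.
It therefore suffices to show that $\pi_1(U(\mathbb{C}))$ acts irreducibly on $H_t(\psi)$.

Put $T=E(\mathbb{C})$, and pull the family back to $U'=x^{-1}(U(\mathbb{C}))\subset T$.
The fibre over $R\in U'$ becomes $T\setminus\{\pm nR\}$.
The set $\Sigma=[n](T\setminus U')$ is finite, is stable under $-1$, and contains $T[2]$.
Choose a base point $R$ with $P=nR\notin\Sigma$.
Choose the arcs and discs of Section \ref{top} so that $\Delta_i\cap x(\Sigma)=\{e_i\}$.

Identify $D_i$ with the unit disc in such a way that $-1$ acts by $z\mapsto -z$; then $D_i\cap\Sigma=\{0\}$.
For $0\leq s\leq 1$, let $\phi_s$ be the homeomorphism of $T$ that is the identity outside $D_i$, rotates a slightly smaller concentric disc through the angle $2\pi s$, and interpolates the angle linearly on the collar.
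Then $\phi_1=\tau_i$ and $\phi_s(-P)=-\phi_s(P)$.
The loop $s\mapsto\phi_s(P)$ avoids $\Sigma$ and is contractible in $T$.
It therefore lifts under $[n]$ to a closed loop in $U'$ based at $R$.

Along this loop, the maps $\phi_s$ identify the fibres with $T\setminus\{\pm P\}$.
So its monodromy on $H^1(T\setminus\{\pm P\},\cL_\psi)$ is $\tau_i^{\pm1}$, up to a scalar coming from the identification $\tau_i^*\cL_\psi\simeq\cL_\psi$.
By Corollary \ref{three}, no line in this two-dimensional space is stable under all three loops.
\end{proof}

From now on we fix such a $t$, and put $A_1=E_t$.
The next lemma is the usual construction of real multiplication from a dihedral cover; compare \cite{TTV,El}.

\begin{Lem}
\label{rm}
For $d\in\{3,p,3p\}$, there is an abelian variety $A_d/F$ with real multiplication by $\mathbb{Q}(\zeta_d+\zeta_d^{-1})$ such that, for every $\ell$ and every $\psi:\mu_n\to\Ql^\times$ of order $d$, some $\ell$-adic component of $A_d$ restricts to $H_t(\psi)$ on $G_L$.
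\end{Lem}

\begin{proof}
The curve $C_t$ has automorphisms
\[
\sigma(Z,w)=(Z,\zeta_nw),\qquad \iota(Z,w)=(-Z,w^{-1}),
\]
with $\iota^2=1$ and $\iota\sigma\iota=\sigma^{-1}$.
The endomorphisms $\iota$ and $\theta=\sigma+\sigma^{-1}$ of its Jacobian commute, are defined over $F$, and are fixed by the Rosati involution.
Let $m_d$ be the minimal polynomial of $\zeta_d+\zeta_d^{-1}$ over $\mathbb{Q}$.
Define $A_d$ to be the identity component of $\ker(\iota-1)\cap\ker m_d(\theta)$, with $\zeta_d+\zeta_d^{-1}$ acting as $\theta$.

Removing the two ramification points from $C_t$ changes only the $\mu_n$-invariant part of $H^1(C_t,\Ql)$.
So for $\psi\neq 1$, the $\psi$-eigenspace of $H^1(C_t,\Ql)$ is $H_t(\psi)$.
The eigenspaces of $\theta$ on $H^1(A_d,\Ql)$ are therefore the spaces
\[
\bigl(H_t(\psi)\oplus H_t(\psi^{-1})\bigr)^{\iota=1},\qquad \psi\text{ of order }d.
\]
As $\iota$ exchanges the two summands, this space is $G_L$-isomorphic to $H_t(\psi)$.
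In particular each root of $m_d$ has a two-dimensional eigenspace, so $\dim A_d=\deg m_d$.
\end{proof}

\begin{Lem}
\label{red}
Let $\psi:\mu_n\to\Ql^\times$ be non-trivial, with reduction $\bar\psi$.
Up to semisimplification, the reduction of the $G_L$-representation $H_t(\psi)$ is $H_t(\bar\psi)$ if $\bar\psi\neq 1$, and is $H^1(E_t,\Fl)$ if $\bar\psi=1$.
\end{Lem}

\begin{proof}
Define $\cL_\psi$ over $\mathbb{Z}_\ell[\mu_n]$, let $\varpi$ be a uniformizer of this ring, and let $M$ be the resulting integral $H^1$.
The integral $H^0$ and $H^2$ vanish.
So the long exact sequence for multiplication by $\varpi$ identifies $M[\varpi]$ and $M/\varpi M$ with $H^0$ and $H^1$ of $\cL_\psi/\varpi$.
In the Grothendieck group of $G_L$-representations over $\Fl$, the reduction of $H_t(\psi)$ is thus
\[
[M/\varpi M]-[M[\varpi]]=[H^1(Y_t,\cL_{\bar\psi})]-[H^0(Y_t,\cL_{\bar\psi})].
\]
If $\bar\psi\neq 1$, the last term is zero.
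If $\bar\psi=1$, it is the trivial representation, and we use the residue sequence
\[
0\to H^1(E_t,\Fl)\to H^1(Y_t,\Fl)\to\Fl(-1)\to 0.
\]
In this case $\ell$ divides $n$, so $G_L$ acts trivially on $\Fl(-1)$, and the two trivial terms cancel.
\end{proof}

Proposition \ref{chain} now follows from Lemmas \ref{rm} and \ref{red}, applied to the following characters of $\mu_n$.
\begin{itemize}
\item A character of order $3$ stays non-trivial modulo $5$. Since $\dim A_3=1$, Lemma \ref{irred} gives (1).
\item Modulo $p$, a character of order $3p$ agrees with one of order $3$, and is non-trivial. So $A_3\equiv_pA_{3p}$, and this congruence is irreducible by Lemma \ref{irred}.
\item Modulo $3$, a character of order $3p$ agrees with one of order $p$, and is non-trivial. So $A_{3p}\equiv_3A_p$, and this congruence is irreducible for the same reason.
\item Modulo $p$, a character of order $p$ is trivial. So $A_p\equiv_pA_1$. \hfill$\Box$
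\end{itemize}

\section{Proof of Theorem \ref{main}}
\label{pfmain}

We quote two modularity theorems.
A Galois representation is called modular if it is attached to a Hilbert newform of parallel weight $2$.
We use the cohomological normalization, and write $\epsilon$ for the $\ell$-adic cyclotomic character.

The first is the standard lifting theorem, which rests on work of Kisin \cite{Ki}, Gee, and Barnet-Lamb-Gee-Geraghty.
See also the proof of \cite[Theorem 2]{FLS}, and \cite[Theorem 2.4]{MPV} for this formulation.

\begin{Thm}[{\cite[Th\'eor\`eme 3.2.2]{BD}}]
\label{mlt}
Let $F$ be totally real and $\ell\neq 2,5$ a prime.
Let $\rho:G_F\to\mathrm{GL}_2(\Ql)$ be continuous, unramified almost everywhere, and of determinant $\epsilon^{-1}$.
Assume that, at each place above $\ell$, it is potentially semistable with Hodge-Tate weights $\{0,1\}$ for every embedding.
If $\bar\rho$ is the reduction of a modular representation and $\bar\rho|_{G_{F(\zeta_\ell)}}$ is irreducible, then $\rho$ is modular.
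\end{Thm}

The second is the outcome of the Langlands-Tunnell theorem and Wiles' 3-5 switch.

\begin{Thm}[{\cite[Theorem 3]{FLS}}]
\label{five}
An elliptic curve $A$ over a totally real field $F$ is modular provided that $G_{F(\zeta_5)}$ acts absolutely irreducibly on $A[5]$.
\end{Thm}

We also recall that the $\ell$-adic components of an abelian variety $A/F$ with real multiplication form a compatible system with determinant $\epsilon^{-1}$ \cite{Ri}.
They are potentially semistable with Hodge-Tate weights in $\{0,1\}$, and the determinant forces both weights to occur at every embedding.
If one component is modular, then so are all components for all $\ell$, and we call $A$ modular.
For elliptic curves this agrees with the definition in the introduction, by local-global compatibility.

\begin{Cor}
\label{step}
Let $F$ and $L$ be as in the introduction, and let $A\equiv_\ell A'$ be an irreducible congruence with $\ell\in\{3,p\}$.
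If $A$ is modular, then so is $A'$.
\end{Cor}

\begin{proof}
Let $\rho$ and $\rho'$ be the components that give the congruence.
By Schur's lemma, $\mathrm{Hom}_{G_L}(\bar\rho,\bar\rho')$ is a line.
The group $\mathrm{Gal}(L/F)$ has order $2$ and acts on this line by a character $\eta$ with values $\pm1$.
Thus $\bar\rho'$ is the reduction of the modular representation $\rho\otimes\eta$.
Since $F(\zeta_\ell)\subset L$, Theorem \ref{mlt} applies to $\rho'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $E$ has complex multiplication over $\bar K$, it is modular by automorphic induction of its Hecke character.
Otherwise, Serre's open image theorem \cite{Se} gives a prime $p\geq 7$ such that $G_K$ acts on $E[p]$ through the whole of $\mathrm{GL}_2(\mathbb{F}_p)$.
Apply Proposition \ref{chain} with this $p$.

As $L/K$ is abelian, the image of $G_L$ on $E[p]$ contains the commutator subgroup $\mathrm{SL}_2(\mathbb{F}_p)$.
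So $G_L$ acts absolutely irreducibly on $E[p]$ and on its twist $A_1[p]$.
Hence all three congruences in \eqref{eqchain} are irreducible.

By Theorem \ref{five}, $A_3$ is modular.
By Corollary \ref{step}, so are $A_{3p}$, then $A_p$, and then $A_1$ over $F$.
The extension $F/K$ is abelian and totally real, and the $p$-adic representation of $A_1$ remains irreducible on $G_F$.
Under these conditions modularity descends from $F$ to $K$, by Langlands' cyclic base change (\cite{La}; see \cite[Lemma 5.1]{Th} for the statement).
Thus $A_1$ is modular over $K$, and so is its quadratic twist $E$.
\end{proof}

\begin{Rem}
\label{compare}
In \cite{OA}, the family $C_t$ is studied through semistable models at two boundary points.
A symplectic basis of the integral homology is constructed, showing that it is free over $\mathbb{Z}[\mu_n]$.
The vanishing cycles are then identified in this basis, and two monodromy operators are computed by the Picard-Lefschetz formula.
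None of these steps is needed here.
Irreducibility comes from Corollary \ref{three}, which concerns the torus rather than its cover, and does not require knowing the character $\chi$ away from the punctures.
The congruences come from the long exact sequence in Lemma \ref{red}.

The parameter $t$ in \cite{OA} must also satisfy local and genericity conditions.
Their absence here is due to the strength of Theorem \ref{mlt}, and we do not reprove the imaginary quadratic case.
We know \cite{LH} only through \cite{MPV}, and so cannot compare our argument with the one given there.
\end{Rem}

\begin{Rem}
The idea of propagating modularity along congruences that remove one prime at a time from the order of the monodromy goes back to Darmon \cite{Da}.
The description of the action of Dehn twists on twisted cocycles, from which Lemma \ref{one} starts, is classical; see for instance \cite{Gh}.
\end{Rem}

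\end{document}
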